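\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\good}{\mathrm{good}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
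\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[A tropical realization]{A tropical realization for the $K$-theory of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $K$-theory spectrum of varieties was modelled on the scissors congruence of polyhedra. In characteristic zero we turn this analogy into a map of spectra, which sends an algebraic torus to its tropicalization and does not factor through mixed motives. It rests on a form of weak factorization valid in all homological degrees. We deduce that the cuspidal homology of $\GL_n(\Z)$, for every $n$ and all algebraic coefficients, embeds through monomial maps into the higher $K$-groups of complex varieties and into the homology of the Cremona group of rank $n$.
\end{abstract}
\maketitle

\section{Motivation}

Let $k$ be a field of characteristic zero and $K(\V_k)$ the spectrum of Zakharevich \cite{Za} and Campbell \cite{Ca}, whose $\pi_0$ is the Grothendieck ring of varieties. Campbell, Wolfson and Zakharevich ask which arithmetic or geometric information its higher homotopy groups contain \cite{CWZ}. Elements are easy to write down, since a group $G$ acting on a variety $X$ gives a map $\Sigma^\infty_+BG\to K(\V_k)$, and so
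\[
a_X\colon H_*(G,\Q)\longrightarrow K_*(\V_k)_\Q .
\]
The difficulty is to prove that they are nonzero. The realization to mixed motives of Braunling, Groechenig and Nanavaty \cite{BGN} gathers the cohomological tests into a single map. But it already loses track of the simplest examples: it cannot see translations of a torus.

In this paper we construct a realization whose target is the scissors congruence of polyhedra. A monomial map has a tropicalization, which is an integral affine transformation of $\R^n$. An arbitrary birational or piecewise automorphism does not act on $\R^n$. Our result says: \emph{On rational homology, every piecewise isomorphism of varieties can be tropicalized.}

Let $k_0$ be algebraically closed of characteristic zero and let $F$ be a finite extension of $F_0:=k_0(t_1,\dots,t_d)$, where $d\geq0$. Fix $\gamma\in\R^d$ with $\Q$-linearly independent coordinates and put $\Gamma:=\sum\Q\gamma_i$. One should think of $\gamma_i$ as the valuation of $t_i$. A \emph{polyhedron} in $\R^r$ is given by finitely many inequalities $\langle m,x\rangle\geq c$ with $m\in\Z^r$ and $c\in\Gamma$; it need not be bounded. Let $\cP_r$ be the $\Q$-span of the indicator functions of polyhedra, up to equality almost everywhere. It is a module over $G_r:=\GL_r(\Z)\ltimes\Gamma^r$, and we set
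\[
K(\cP_r):=(H\cP_r)_{hG_r},\qquad\text{so that}\qquad \pi_*K(\cP_r)=H_*(G_r,\cP_r).
\]
This is the form which rational scissors congruence $K$-theory takes by \cite{BGMMZ}; we use it as the definition. Finally, let
\[
\Mon_n:=\GL_n(\Z)\ltimes\langle t_1,\dots,t_d\rangle^n
\]
be the group of monomial automorphisms of $\Gm^n$ whose coefficients are monomials in $t$. It is a subgroup of $G_n$ through $t_i\mapsto\gamma_i$.

\begin{theorem}\label{thm_Trop}
For every $r\geq0$ there is a map of spectra
\[
\Trop_r\colon K(\V_F)\longrightarrow K(\cP_r)
\]
with the following properties.
\begin{enumerate}
\item It kills the classes coming from varieties of dimension less than $r$.
\item If $X$ is integral of dimension $r$, then $\Trop_r\circ\, a_X$ factors through $H_*(\Bir(X),\Q)$.
\item For $X=\Gm^r$ the composite $\Trop_r\circ\, a_X\colon H_*(\Mon_r,\Q)\to H_*(G_r,\cP_r)$ is induced by $\Mon_r\subset G_r$ and $1\mapsto 1_{\R^r}$.
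\end{enumerate}
\end{theorem}

The proof is completed in \S\ref{sect_Trop}. To say what this detects, put $E_j:=\Lambda^j(\Q^n\otimes\Q^d)$. Then
\begin{equation}\label{eq_Dec}
H_m(\Mon_n,\Q)=\bigoplus_{i+j=m}H_i(\GL_n(\Z),E_j).
\end{equation}
Call a class a \emph{boundary class} if each of its components comes from the boundary of the Borel--Serre compactification. The quotient of \eqref{eq_Dec} by the boundary classes is dual to interior cohomology, which contains all cuspidal cohomology. We write $\Cr_n(k):=\Bir(\mathbb{P}^n_k)$.

\begin{theorem}\label{thm_Cusp}
Let $k$ be any field of characteristic zero, let $t_1,\dots,t_d\in k$ be algebraically independent over $\Q$, and let $n\geq1$. Suppose $\alpha\in H_m(\Mon_n,\Q)$ is not a boundary class.
\begin{enumerate}
\item The image of $\alpha$ in $K_m(\V_k)_\Q$ is nonzero. It does not even come from varieties of dimension less than $n$.
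\item The image of $\alpha$ in $H_m(\Cr_n(k),\Q)$ is nonzero.
\end{enumerate}
On the other hand, the realization to mixed motives kills all summands of \eqref{eq_Dec} with $j>0$.
\end{theorem}

See \S\ref{sect_Cusp}. For $k=\C$ this gives, for instance, nonzero classes attached to
\begin{itemize}
\item Ramanujan's cusp form $\Delta$, in $K_{11}(\V_\C)_\Q$ and $H_{11}(\Cr_2(\C),\Q)$,
\item its symmetric powers, one for each dimension $n\geq2$,
\item any cohomological cuspidal automorphic representation of $\GL_n/\Q$ of level one.
\end{itemize}

The first nontrivial higher classes were found in \cite{CWZ}. Braunling and Groechenig \cite{BG} then let $\GL_n(\Z)$ act on tori and abelian varieties. They showed, among other things, that $K_*(\Z)$ splits off once $[\Gm]$ is inverted. Their idea is the origin of our classes, but their result concerns stable homology, whereas cuspidal homology is unstable. Lieber \cite{Lie} derives realizations from six functor formalisms, and Zhang \cite{Zh} lifts motivic integration to the completed spectrum. On the side of birational groups, Lin and Shinder \cite{LS} obtained homomorphisms, that is classes of degree one, from weak factorization. Szymik \cite{Sz} studies the stable homology of the Cremona groups. Tropicalization itself is known for birational maps preserving a volume form \cite{KS}, and on the level of $K_0$ polyhedra enter through the work of Hrushovski and Kazhdan \cite{HK}.

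We proceed in two steps: (1) We realize varieties in a chain complex whose generators of degree $p$ are points with $p$-dimensional stabilizer for a torus action. (2) We read off polyhedral cones from the tangent weights at these points. Three ingredients are borrowed.
\begin{itemize}
\item That a $\Gm$-action is a cobordism between birational models is due to Morelli and W\l odarczyk \cite{Wl}, and underlies weak factorization \cite{AKMW}. We use tori of all ranks. We do not need the weak factorization theorem, only functorial resolution.
\item That tangent weights, modulo blow-ups, lead to arithmetic groups was discovered by Kontsevich, Pestun and Tschinkel for finite abelian group actions \cite{KPT}. Our complex of symbols is a variant of that of Lee and Szczarba \cite{LSz}.
\item The passage from $K$-theory to a chain complex in \S\ref{sect_Charts} is a version of the trace map of \cite{BGMMZ}.
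\end{itemize}

\subsection{Running conventions}

Varieties are reduced, separated and of finite type. In \S\S\ref{sect_Chains}--\ref{sect_Trop} they are over $k_0$ and points are closed points, unless we say otherwise. All complexes are homologically graded complexes of $\Q$-vector spaces. We write $\int f\,d\chi$ for the integral of a constructible function against the Euler characteristic. It satisfies Fubini's theorem, and the integral of a function invariant under a torus equals its integral over the fixed locus. We put $S:=\Gm^d$, with coordinates $t_1,\dots,t_d$.

\section{Realization to Chains of Torus Actions}\label{sect_Chains}

\subsection{Introduction}

We want to define invariants of a smooth variety by local formulas on a normal crossings compactification. For $K_0$ it is enough to connect any two compactifications. For the spectrum we also need homotopies between such connections, and so on. It is easy to produce all of these if singular varieties are allowed. We then show that the singularities can be removed without changing homology.

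\subsection{Preliminary remarks on torus actions}

Let $T$ be a torus. A \emph{$T$-variety} is an integral variety $W$ with a $T$-action which is covered by invariant affine opens. We write $H_x$ for the stabilizer of $x$, $\hat H_x$ for its character group, and $W_p$ for the set of points with $\dim H_x=p$. Let $o_x$ be the orientation line of $\hat H_x\otimes\R$, a one-dimensional $\Q$-vector space. Only finitely many stabilizers occur. Define $C_p(W)$ to be the space of invariant constructible functions $\beta$ on $W_p$ with $\beta(x)\in o_x$.

Write $y\leadsto x$ if $Tx$ has codimension one in $\overline{Ty}$. Then $H_y\subset H_x$, and $\lim_{s\to0}\lambda(s)y\in Tx$ for some cocharacter $\lambda$ of $H_x$. Choose $w\in\hat H_x$ trivial on $H_y$ with $\langle\lambda,w\rangle>0$, and identify $o_y$ with $o_x$ by $o\mapsto w\wedge o$. We put
\[
(\partial\beta)(y):=\sum_{Tx\,:\,y\leadsto x}\beta(x).
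\]
This function is constructible. Indeed, an invariant affine open embeds in a representation, where the limits are coordinate projections. The normalization of $\overline{Ty}$ is a toric variety with the same orbits, and the sum runs over the rays of its fan. A two-dimensional cone has two rays, which contribute with opposite signs. Hence $\partial^2=0$.

Extension by zero from an invariant open subset is a chain map. If $T'\subset T$ is a subtorus and $W\to W'$ is an equivariant $T'$-torsor over a $T/T'$-variety, then $C_\bullet(W)=C_\bullet(W')$.

\begin{lemma}
Let $\pi\colon W'\to W$ be a proper morphism of $T$-varieties. For $\beta\in C_p(W)$ and $x'\in W'_p$, put $(\pi^*\beta)(x'):=\beta(\pi x')$ if $\pi x'\in W_p$, and zero otherwise. Then $\pi^*$ is a chain map, functorial in $\pi$.
\end{lemma}

\begin{proof}
Functoriality holds because stabilizers can only grow under $\pi$. Let $y'\in W'_{p-1}$ and $y=\pi y'$. By properness, the support of the fan of $\overline{Ty'}$ is the preimage of the support of the fan of $\overline{Ty}$. We compute $(\partial\pi^*\beta)(y')$. If $y\in W_{p-1}$, the first fan subdivides the second and exactly the rays of the second contribute. This gives $(\partial\beta)(y)$. If $y\in W_p$, only the two rays in the kernel of the map of fans contribute, and they cancel. If $\dim H_y>p$, no ray contributes.
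\end{proof}

Let $I\neq0$ be an invariant ideal sheaf on $W$, with blow-up $\pi\colon W'\to W$. Form
\[
R:=\operatorname{Spec}_W\bigoplus_{a\in\Z}I^az^a,\qquad I^a:=\mathcal{O}_W\text{ for }a\leq0 .
\]
It is a $T\times\Gm$-variety; let $\varepsilon$ be the weight of $z$. The fixed locus of $\Gm$ is a copy of $V(I)$. Its complement is the union of $R^-:=\{z^{-1}\neq0\}$ and $R^+:=R\setminus V(Iz)$, which are $\Gm$-torsors over $W$ and $W'$. They meet exactly over $W\setminus V(I)$. We thus obtain chain maps $i^-\colon C_\bullet(W)\to C_\bullet(R)$ and $i^+\colon C_\bullet(W')\to C_\bullet(R)$. For $\beta\in C_p(W)$ let $h\beta\in C_{p+1}(R)$ be $\varepsilon\wedge\beta$ on $V(I)$ and zero elsewhere.

\begin{lemma}\label{lem_Rees}
We have $\partial h+h\partial=i^+\pi^*-i^-$.
\end{lemma}

\begin{proof}
Apply both sides to $\beta\in C_p(W)$ and evaluate at $y\in R_p$. If $y$ is fixed by $\Gm$, both sides vanish, the left one since $\varepsilon\wedge w=-w\wedge\varepsilon$. Otherwise let $x\in W$ be the image of $y$. Then $H_y$ embeds in $H_x$, so $\dim H_x\geq p$. Only orbits in $\overline{Tx}\cap V(I)\cap W_p$ can contribute to $(\partial h\beta)(y)$, and the only candidate is $Tx$.

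If $x\notin V(I)$ or $x\notin W_p$, both sides therefore vanish. If $x\in V(I)\cap W_p$, then $y\leadsto x$ in $R$, and $y$ lies in exactly one of $R^\pm$. The character $w$ may be taken to be $\pm\varepsilon$ modulo characters of $H_x$. Both sides then equal $\pm\beta(x)$.
\end{proof}

\subsection{Recollections}\label{sect_Res}

We use resolution of singularities in the following form. Let $W$ be a variety, $\partial W$ a nowhere dense closed subset, and $\bar Z_1\subset\dots\subset\bar Z_m$ closed subvarieties with no component in $\partial W$. Assume $W$ and all $\bar Z_i$ are smooth outside $\partial W$. \emph{Then there is a sequence of blow-ups with centres over $\partial W$ after which $W$ is smooth, the preimage of $\partial W$ is a simple normal crossings divisor $D$, and the strict transforms of the $\bar Z_i$ are smooth and transversal to $D$. The sequence commutes with smooth morphisms, up to blow-ups with empty centre. If $W$ is smooth, so are all centres.}

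To obtain it, first resolve $W$ and principalize the ideal of $\partial W$ functorially \cite[Chapter 3]{Ko}. Then, for $i=m,\dots,1$, apply functorial embedded resolution with boundary \cite{BM,Te} to $\bar Z_i$ in $(\bar Z_{i+1},D\cap\bar Z_{i+1})$, where $\bar Z_{m+1}:=W$, and blow up the same centres in $W$. These centres lie in $D\cap\bar Z_{i+1}$ and have normal crossings with $D$, so the $\bar Z_j$ with $j>i$ stay smooth and transversal to the boundary. By functoriality, the centres are invariant under any algebraic group acting on the data.

\subsection{The complex of models}

Let $U$ be smooth, connected and quasi-projective. A \emph{model} of $U$ consists of a torus $T$, a $T$-variety $W$, a dense invariant open $W^\circ$ and a $T$-torsor $W^\circ\to U$, such that
\begin{description}
\item[$(\sharp)$] every orbit in $W^\circ$ is closed in $W$.
\end{description}
We put $\partial W:=W\setminus W^\circ$. A compactification of $U$ is a model with $T=1$. An \emph{elementary map} $(W,T)\to(W',T/T')$, for a subtorus $T'$, is an equivariant $T'$-torsor over an open subset of $W'$ which restricts to a map $W^\circ\to W'^\circ$ over $U$. It induces a chain map, and we define
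\[
\cB(U):=\operatorname*{colim}_W C_\bullet(W),
\]
the ordinary colimit over all models and elementary maps.

Suppose $I$ is an invariant ideal with $V(I)\subset\partial W$. Then $W'$ and $R$ are models, with $R^\circ=W^\circ\times\Gm$. The maps from $R^\pm$ to $R$, $W$ and $W'$ are elementary. So in $\cB(U)$ Lemma \ref{lem_Rees} reads
\begin{equation}\label{eq_Homotopy}
\partial h\beta+h\partial\beta=\pi^*\beta-\beta .
\end{equation}

A \emph{flag} in $U$ is a chain $Z_\bullet$ of smooth closed subvarieties. In a model, let $\bar Z_i$ be the closure of the preimage of $Z_i$. The model is \emph{good} for $Z_\bullet$ if $W$ and all $\bar Z_i$ are smooth, and if each $x\in W$ admits \emph{coordinates} in the following sense. These are semi-invariant functions $(y_b)_{b\in B}$ near $x$ which form a regular system of equations of the orbit $Tx$, such that $\partial W$ and each $\bar Z_i$ are near $x$ unions of some of the subvarieties
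\[
W_A:=\{y_b=0\text{ for all }b\notin A\},\qquad A\subset B .
\]
By Luna's slice theorem \cite{Lu}, coordinates give a strongly \'etale map from an invariant affine neighbourhood of $x$ to $T\times^{H_x}\A^B$, under which $\partial W$ and the $\bar Z_i$ are preimages of unions of coordinate subspaces. Such a map preserves stabilizers, and it matches up the points whose orbit closure contains the central orbit.

Let $\cB^{\good}(U,Z_\bullet)$ be the colimit of the $C_\bullet(W)$ over the good models only. For the empty flag we write $\cB^{\good}(U)$.

Next, let $Y$ be a projective compactification of $U$, possibly singular. The closure of $W^\circ$ in $W\times Y$ is a model which is proper over $W$. Pulling back to it defines an endomorphism $m_Y$ of $\cB(U)$. If $Y''$ is the closure of $U$ in $Y\times Y'$, then $m_Ym_{Y'}=m_{Y''}$. So the $m_Y$ are commuting idempotents and their kernels form a directed system. Put
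\[
\cB^\infty(U):=\cB(U)\Big/\bigcup_Y\ker m_Y .
\]
Since $m_{Y''}$ kills $1_Y-1_{Y'}$, the constant functions $1_Y\in C_0(Y)$ all define the same element $1\in\cB^\infty(U)$.

\subsection{Factorization in all degrees}

\begin{theorem}\label{thm_Fact}
For every flag $Z_\bullet$ in $U$, the maps
\[
\cB^{\good}(U,Z_\bullet)\overset{\iota}{\longrightarrow}\cB(U)\longrightarrow\cB^\infty(U)
\]
are quasi-isomorphisms.
\end{theorem}

\begin{proof}
Apply \S\ref{sect_Res} to a model. The result is a good model, since invariant smooth subvarieties have semi-invariant local equations. Elementary maps are smooth, so pulling back to the resolution defines a chain map $\rho\colon\cB(U)\to\cB^{\good}(U,Z_\bullet)$. Add up the homotopies \eqref{eq_Homotopy} over the blow-ups of the sequence. The formation of $R$ commutes with smooth base change, and an empty centre contributes zero. The sum is therefore compatible with elementary maps, and is a homotopy from the identity to $\iota\rho$.

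The same formula gives a homotopy from the identity to $\rho\iota$, provided that for good $W$ all intermediate blow-ups and all the varieties $R$ are good. By functoriality we may check this for $T\times^{H_x}\A^B$. This is a smooth toric variety, and the input of the algorithm is invariant under its big torus. So each centre is smooth and torically invariant, that is, locally a coordinate subspace. Hence each blow-up and each $R$ is a smooth toric variety in which the boundary and the $\bar Z_i$ are torically invariant. The $\bar Z_i$ stay smooth, since they undergo the same construction along a coordinate subspace. Thus $\iota$ is a homotopy equivalence.

Now let $Y\subset\mathbb{P}^N$ be a compactification. On a smooth model, the closure of $W^\circ$ in $W\times Y$ is the blow-up of the base ideal of the linear system without fixed components defining $W\dashrightarrow\mathbb{P}^N$. This ideal is invariant, is trivial on $W^\circ$, and commutes with smooth base change. By \eqref{eq_Homotopy}, $m_Y\iota$ is homotopic to $\iota$. So the idempotent $m_Y$ is the identity on homology, and its kernel is acyclic. The directed union of these kernels is then acyclic too.
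\end{proof}

\begin{remark}\label{rmk_Faces}
The three complexes are natural in two ways. A model of $U$ is a model of any dense open subset of $U$. And if $Z\subset U$ is closed, smooth and connected, we can pull back chains to the model $\bar Z$ of $Z$. Both operations are compatible with the $m_Y$ and preserve $1$. A good model of $(U,Z_\bullet)$ yields good models of $U\setminus Z_1$ and of the components of the largest $Z_i$, for the induced flags.
\end{remark}

\begin{remark}\label{rmk_Equi}
Suppose a torus $E$ acts on $U$. One can then use models with a commuting lift of this action, together with $E$-invariant chains, equivariant elementary maps and equivariantly embedded $Y$. Coordinates are taken with respect to $T\times E$. The proof above applies unchanged. We mark the resulting complexes by a subscript $E$. They map to the previous ones.
\end{remark}

\section{Realization maps}

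\subsection{Generalities on chains of varieties}\label{sect_Charts}

A \emph{chart} on an $F_0$-variety $X$ is a piecewise isomorphism of $X$ onto a constructible subset of $\A^\infty=\bigcup_N\A^N_{F_0}$. Every variety has one. Let $\Xi_q$ be the set of scheme points of $(\A^\infty)^{q+1}$ at which none of the $q+1$ projections changes the residue field. Let $D_q$ be the space of constructible functions supported in $\Xi_q$, each living on a finite-dimensional affine space. Pushforward along projections makes $D_\bullet$ a complex, filtered by the dimension of the support. A variety with $q+1$ charts defines an element of $D_q$, the indicator function of its image.

\begin{lemma}\label{lem_Trace}
There is a map of spectra $K(\V_{F_0})\to HD_\bullet$ which respects the dimension filtration. If $G$ acts on $X$ and $x$ is a chart, then its composite with $a_X$ is induced by the map of the homogeneous bar complex sending $(g_0,\dots,g_q)$ to $(X,xg_0,\dots,xg_q)$.
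\end{lemma}

\begin{proof}
Run the iterated $S_\bullet$-construction of \cite{Ca} for varieties with $q+1$ charts, and call the result $K^{(q)}$. An object of this construction is a variety $X$ with closed filtrations, and charts are determined by their values on $X$. So, level by level, the fibre of $|q\mapsto K^{(q)}|\to K(\V_{F_0})$ over such an object is the realization of $q\mapsto\{\text{charts on }X\}^{q+1}$. This is contractible, so the map is an equivalence. The indicator function is additive and gives maps $K^{(q)}\to H\pi_0K^{(q)}\to HD_q$, natural in $q$. Take the realization.
\end{proof}

We now resolve $D_q$ by smooth varieties. Consider smooth connected quasi-projective $k_0$-varieties $U$ with a dominant morphism to $S$ and $q+1$ charts on the generic fibre. They have no automorphisms. Let $\cS_{q,m}$ have as a basis the isomorphism classes of such $U$ together with a flag $\emptyset\neq Z_1\subsetneq\dots\subsetneq Z_m\subsetneq U$. For $m\geq1$ the differential is $\sum_{i=0}^{m+1}(-1)^id_i$, where
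\begin{itemize}
\item $d_0$ removes $Z_1$ from all members,
\item $d_i$ forgets $Z_i$, for $1\leq i\leq m$,
\item $d_{m+1}$ is the sum of those components of $Z_m$ which dominate $S$, with the induced flags.
\end{itemize}
A flag in which some inclusion fails to be strict counts as zero. In other words, we take normalized chains for the face maps of the $S_\bullet$-construction.

\begin{lemma}\label{lem_Flags}
The augmentation $\cS_{q,\bullet}\to D_q$ is a filtered quasi-isomorphism.
\end{lemma}

\begin{proof}
On the associated graded $d_{m+1}$ disappears, and both sides split over $\xi\in\Xi_q$. The summand of $D_q$ is $\Q$. The summand of $\cS_{q,\bullet}$ is the chain complex of a nonempty simplicial complex. Its vertices are the $U$ whose generic point maps to $\xi$. Its simplices are the chains of open subsets $U_0\supsetneq\dots\supsetneq U_m$ with all $U_0\setminus U_i$ smooth. We show that each finite subcomplex contracts inside the whole complex.

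Its vertices all have the function field $\kappa(\xi)$. Viewing them as sets of local rings, take their union $\mathcal{U}$, a possibly non-separated scheme of finite type. Choose a dense open $U_\infty$ contained in all vertices, on which their charts agree. Filter $\mathcal{U}\setminus U_\infty$ by closed subsets such that each stratum is smooth, and is either contained in or disjoint from each vertex. Let $\Sigma$ be the closed stratum. In a simplex, each $U_0\setminus(U_i\setminus\Sigma)$ is either $U_0\setminus U_i$ or its disjoint union with the closed set $\Sigma$. So it is smooth, and the chains
\[
U_0\supset\dots\supset U_i\supset U_i\setminus\Sigma\supset\dots\supset U_m\setminus\Sigma
\]
are simplices, after deleting repetitions. They form a homotopy from the inclusion to the map $U\mapsto U\setminus\Sigma$. Repeat this with the remaining strata. We end with the constant map $U_\infty$.
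\end{proof}

\subsection{The realization theorem}

A \emph{local invariant} with values in a complex $\cC$ is a family of chain maps $c_U\colon\cB^{\good}(U)\to\cC$, one for each smooth connected quasi-projective $U$ with a morphism to $S$. We require that it is invariant under isomorphisms over $S$, that $c_U=0$ if $U$ does not dominate $S$, and that
\begin{equation}\label{eq_Add}
c_U=c_{U\setminus Z}+\sum_{Z'}c_{Z'}\qquad\text{on }\cB^{\good}(U,Z)
\end{equation}
for every smooth closed $Z\subsetneq U$ with components $Z'$.

\begin{theorem}\label{thm_Real}
A local invariant $c$ determines a map of spectra $\operatorname{R}^c\colon K(\V_{F_0})\to H\cC$ with the following properties.
\begin{enumerate}
\item Suppose $G$ acts over $S$ on a dominant $U$ with generic fibre $X$. Then $\operatorname{R}^c\circ\, a_X$ is
\[
H_*(G,\Q)\overset{1}{\longrightarrow}H_*(G,\cB^\infty(U))\cong H_*(G,\cB^{\good}(U))\overset{c_U}{\longrightarrow}H_*(\cC).
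\]
\item Suppose $c_U=0$ whenever $\dim U<d+r$. Then $\operatorname{R}^c$ kills the classes coming from dimension less than $r$. For $X$ integral of dimension $r$, the map $\operatorname{R}^c\circ\, a_X$ factors through $H_*(\Bir(X),\Q)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Remark \ref{rmk_Faces} we may replace the summand $\Q$ of $(U,Z_\bullet)$ in $\cS_{\bullet,\bullet}$ by $\cB^\infty(U)$ or by $\cB^{\good}(U,Z_\bullet)$. On total complexes we get
\[
D_\bullet\overset{\sim}{\longleftarrow}\cS\overset{1}{\longrightarrow}\cS(\cB^\infty)\overset{\sim}{\longleftarrow}\cS(\cB^{\good})\longrightarrow\cC .
\]
The backward arrows are filtered quasi-isomorphisms by Lemma \ref{lem_Flags} and Theorem \ref{thm_Fact}. The last arrow is $c_U$ on the summands with $q=m=0$, and zero on the others. It is a chain map because $c_U$ does not depend on the chart and satisfies \eqref{eq_Add}. Composing with Lemma \ref{lem_Trace} defines $\operatorname{R}^c$.

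For (1), the charts $xg$ map the bar complexes of $G$ with coefficients in $\Q$, $\cB^\infty(U)$ and $\cB^{\good}(U)$ compatibly to the summands with $m=0$. Under the hypothesis of (2), the zig-zag descends to the quotients by the part of dimension less than $r$. In this quotient of $D_\bullet$ the element $(X,xg_0,\dots,xg_q)$ only depends on the generic point of $X$. So it makes sense for birational $g_i$.
\end{proof}

\section{Example: The tropical realization}\label{sect_Trop}

\subsection{Symbols}

Fix $r$ and put $N:=d+r$. Let $\cC^r_p$ be generated by symbols $[v_1,\dots,v_{N+p}]$, where the $v_i\in\Q^N$ are vectors on which some linear form is strictly positive. A symbol is alternating in the $v_i$, and it is zero if they do not span $\Q^N$. The differential is
\[
\partial[v_1,\dots,v_{N+p}]=\sum_i(-1)^{i-1}[v_1,\dots,\widehat{v_i},\dots,v_{N+p}].
\]
We identify $G_r$ with the group of block matrices $\left(\begin{smallmatrix}1&0\\ u&g\end{smallmatrix}\right)$, where $u\in M_{r\times d}(\Q)$ and $g\in\GL_r(\Z)$, acting on the slice $\{\gamma\}\times\R^r$. It acts on symbols through its action on the vectors, twisted by $\det g$. A spanning configuration has a finite stabilizer, so each $\cC^r_p$ is a projective $\Q[G_r]$-module.

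Send $[v_1,\dots,v_N]$ to $\sgn\det(v_1,\dots,v_N)$ times the indicator function of the cone $\sum\R_{\geq0}v_i$, restricted to the slice. This defines an equivariant chain map $\cC^r\to\cP_r$. Indeed, $N+1$ vectors in an open half-space can be rescaled to lie in an affine hyperplane, and the boundary of the flat simplex which they span there has multiplicity zero away from finitely many rational hyperplanes. No rational hyperplane contains the slice. So we have a map
\begin{equation}\label{eq_Aug}
H\big((\cC^r)_{G_r}\big)\simeq(H\cC^r)_{hG_r}\longrightarrow K(\cP_r).
\end{equation}

Let $U\to S$ be a morphism, $W$ a good model of $U$, and $x\in W_p$. Choose coordinates $(y_b)_{b\in B}$, with weights $w_b\in\hat H_x$. Call $A\subset B$ \emph{admissible} if $|A|=N+p$ and $W_A\not\subset\partial W$. In this case the $w_a$ with $a\in A$ generate $\hat H_x$, since $T$ acts freely on $W^\circ$. Thus
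\[
M_A:=\ker\big(\Z^A\to\hat H_x\big)
\]
has rank $N$. Each $t_i$ is a unit on $W^\circ$. Near $x$ it is therefore a unit times a monomial in those $y_b$ which define components of $\partial W$. All of these indices lie in $A$, and $t_i$ is invariant, so its exponent is an element $m_i\in M_A$.

If $m_1,\dots,m_d$ are linearly dependent, put $s_A:=0$. Otherwise choose $m_{d+1},\dots,m_N\in M_A$ lifting a basis of the torsion-free quotient of $M_A/\langle m_1,\dots,m_d\rangle$, and set
\[
v_a:=(m_1(a),\dots,m_N(a))\in\Z^N,\qquad a\in A .
\]
Order $A$. Let $o$ be the orientation of $\hat H_x\otimes\R$ such that $o\wedge m_1\wedge\dots\wedge m_N$ is the standard orientation of $\R^A$. Define the linear map
\[
s_A\colon o_x\longrightarrow(\cC^r_p)_{G_r},\qquad o\longmapsto[v_a]_{a\in A}.
\]
Changing the order or $m_{d+1},\dots,m_N$ does not affect $s_A$.

\begin{lemma}
Some linear form is strictly positive on all $v_a$, so that $s_A$ is defined. The sum $s(x):=\sum_As_A$ over admissible sets does not depend on the coordinates, and is constructible in $x$.
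\end{lemma}

\begin{proof}
We need an element of $M_A$ with positive entries. If there is none, linear duality provides a cocharacter $\lambda$ of $H_x$ with $\langle\lambda,w_a\rangle\geq0$ for all $a\in A$, not all zero. By the slice description, a general point $y$ of $W_A$ then has a limit under $\lambda$. This limit is fixed by $\lambda$, so it is not in $Ty$. But $y\in W^\circ$, which contradicts $(\sharp)$.

For $b\in B$ record $w_b$ and the set of components of $\partial W$ through $x$ on which $y_b$ vanishes. By inclusion and exclusion, the number of indices with a given record is determined by the $H_x$-modules $T_xW/T_x(Tx)$ and the intersections in it of the tangent spaces of these components. The entries of $m_1,\dots,m_d$ are orders of vanishing along the divisorial components. So $s(x)$ is intrinsic. On a slice it only depends on which coordinates vanish.
\end{proof}

\begin{proposition}\label{prop_Local}
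The formula
\[
c_U(\beta):=\int_{W_p/T}s(x)\big(\beta(x)\big)\,d\chi,\qquad\beta\in C_p(W),
\]
defines a local invariant with values in $(\cC^r)_{G_r}$. It vanishes if $\dim U<d+r$.
\end{proposition}

Here $W_p/T$ is the piecewise geometric quotient.

\begin{proof}
The formula is compatible with elementary maps. Let us show that it is a chain map. By Fubini it suffices to prove, for $x\in W_p$, that
\begin{equation}\label{eq_Wall}
\int_{\{y\,:\,y\leadsto x\}/T}s(y)\,d\chi=\partial s(x).
\end{equation}
We may compute on the slice $\A^B$. The set of $y\leadsto 0$ is a union of coordinate tori $\Gm^{B'}$, and the integrand is constant on each. The group $H_x$ acts on such a torus through a quotient of dimension one, so $\chi(\Gm^{B'}/H_x)=0$ unless $B'=\{b\}$. We are left with one orbit $y$ for each $b$ such that $w_b$ has infinite order.

At this point $\hat H_y=\hat H_x/w_b$, and the coordinates are indexed by $B\setminus b$. A set $A'$ is admissible at $y$ if and only if $A=A'\cup b$ is admissible at $x$. Projection gives an isomorphism $M_A\cong M_{A'}$ which preserves $m_1,\dots,m_d$. So $s_{A'}$ arises from $s_A$ by deleting $v_b$. If $b$ is the $i$-th element of $A$, then $o=(-1)^{i-1}w_b\wedge o'$, which is the sign in $\partial$. Finally, if $w_b$ has finite order, then $M_A$ contains a multiple of the basis vector at $b$. The $v_a$ with $a\neq b$ then do not span, and this term of $\partial s_A$ is zero. This proves \eqref{eq_Wall}.

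If $m_1,\dots,m_d$ are linearly independent at some point, then the $t_i$ are algebraically independent on $U$. Hence $c_U=0$ unless $U$ dominates $S$. For \eqref{eq_Add} use coordinates adapted to $Z$. An admissible set for $U$ is admissible for $U\setminus Z$ if $W_A\not\subset\bar Z$, and for a component of $Z$ otherwise. In both cases $s_A$ is unchanged. The last claim follows from $|B|=\dim U+p$.
\end{proof}

\begin{example}
Let $d=0$ and $r=2$, and blow up a boundary point of a surface. The variety $R$ has one fixed point, with weights $(1,1,-1)$. Its symbol is $\pm[e_1,e_2,e_1+e_2]$, whose boundary cuts a quadrant into two. The two pieces are the symbols of two points on the exceptional curve, and the rest of that curve has Euler characteristic zero.
\end{example}

\subsection{The value on tori}

\begin{proof}[Proof of Theorem \ref{thm_Trop}]
View $F$-varieties as $F_0$-varieties, apply Theorem \ref{thm_Real} to the invariant of Proposition \ref{prop_Local}, and compose with \eqref{eq_Aug}. The resulting map satisfies (1) and (2). We show that it satisfies (3) up to a positive integer factor $e$, and define $\Trop_r$ by dividing by $e$.

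Choose a smooth quasi-projective $Q\to S$ with function field $F$. Let $E=\Gm^r$, with coordinates $x_1,\dots,x_r$, and $U:=Q\times E$. The group $\Mon_r$ acts on $U$ over $S$ and normalizes the translations by $E$. So it acts on the complexes of Remark \ref{rmk_Equi}, and we may use these in Theorem \ref{thm_Real}(1).

Apply Proposition \ref{prop_Local} with $(d,r)$ replaced by $(d+r,0)$ and with the units $t_1,\dots,t_d,x_1,\dots,x_r$. There are then no $m_i$ to choose and no coinvariants to take. We obtain a $\Mon_r$-equivariant chain map
\[
\tilde c\colon\cB^{\good}_E(U)\longrightarrow\cC^r .
\]
We claim that $\tilde c$ lifts $c_U$. Both integrands are $E$-invariant, so it suffices to compare them at a point $x$ whose $T$-orbit is $E$-stable. Here $A=B$ is the only admissible set. If $m_1,\dots,m_d$ are dependent, both symbols vanish, so assume they are not. The stabilizer of $x$ in $T\times E$ is an extension of $E$ by $H_x$. Taking weights of monomials therefore gives a homomorphism $M_A\to\hat E=\Z^r$. It kills $m_1,\dots,m_d$ and sends the exponents of $x_1,\dots,x_r$ to the standard basis. By counting ranks, it identifies the torsion-free quotient of $M_A/\langle m_1,\dots,m_d\rangle$ with $\Z^r$. Thus the exponents of the $x_i$ are a legitimate choice of $m_{d+1},\dots,m_N$, which proves the claim.

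It follows that the map in (3) is induced by the morphism
\[
\Q\longrightarrow\cB^\infty_E(U)\overset{\sim}{\longleftarrow}\cB^{\good}_E(U)\overset{\tilde c}{\longrightarrow}\cC^r\longrightarrow\cP_r
\]
in the derived category of $\Q[\Mon_r]$-modules. Its source and target lie in degree zero, so it is determined by the image of $1$. We compute this on the model $\bar Q\times(\mathbb{P}^1)^r$, where $\bar Q$ is a projective compactification with simple normal crossings boundary.

Only points $(b,z)$ contribute in which $z$ is one of the $2^r$ fixed points of $E$, and $b$ lies on $d$ boundary components along which the orders of $t$ span a $d$-dimensional cone $\sigma_b\subset\R^d$. Such a point contributes the orthant of $z$ if $\gamma\in\sigma_b$, and zero otherwise. The total is $e\cdot1_{\R^r}$, where $e$ is the number of $b$ with $\gamma\in\sigma_b$.

To see that $e>0$, extend the valuation $t_i\mapsto\gamma_i$ to $F$ and take its centre on $\bar Q$. Then $\gamma$ is a positive combination of the orders of $t$ along the boundary components through the centre. Since $\gamma$ lies in no rational hyperplane, these orders span $\R^d$. So the centre is one of the points $b$.
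\end{proof}

\section{Example: Cusp forms}\label{sect_Cusp}

Put $\Lambda:=\GL_n(\Z)$. Let $\mathcal{Q}$ be the module $\cP_n$ for $\Gamma=0$, which is spanned by rational cones. The Borel--Serre boundary is equivariantly homotopy equivalent to the Tits building of proper nonzero subspaces of $\Q^n$ \cite{BS}. So the boundary classes in $H_i(\Lambda,M)$ are those coming from the equivariant homology of the building.

\begin{lemma}\label{lem_Interior}
For any $\Q[\Lambda]$-module $M$, the kernel of the map $H_i(\Lambda,M)\to H_i(\Lambda,\mathcal{Q}\otimes M)$ given by $1_{\R^n}$ consists of boundary classes.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the sphere of rays in $\R^n$. Let $\Sigma'$ be the homotopy colimit of the spheres of the proper nonzero rational subspaces. It maps equivariantly to $\Sigma$ and to the building. Compute the homology of $\Sigma$ by rational polyhedral chains. Those of degree less than $n-1$ compute the homology of $\Sigma'$, and those of degree $n-1$ form $\mathcal{Q}\otimes\det$. With $M':=M\otimes\det$ we get an exact sequence
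\[
H^\Lambda_{i+n-1}(\Sigma',M')\longrightarrow H^\Lambda_{i+n-1}(\Sigma,M')\longrightarrow H_i(\Lambda,\mathcal{Q}\otimes M).
\]
The map in the statement is the Gysin map $p^!$ of the sphere bundle $p\colon\Sigma_{h\Lambda}\to B\Lambda$, followed by the second arrow.

By a theorem of Sullivan \cite{Su}, the rational Euler class of this bundle vanishes on $\SL_n(\Z)$, and hence on $\Lambda$ by transfer. So there is a class $u\in H^{n-1}_\Lambda(\Sigma,\det)$ of degree one on the fibre, and $\alpha=\pm p_*(u\cap p^!\alpha)$ for every $\alpha$. If $\alpha$ is in the kernel, then $p^!\alpha$ comes from $\Sigma'$. The formula shows that $\alpha$ comes from $H_i^\Lambda(\Sigma',M)$, and so from the building.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Cusp}]
Extend $t_1,\dots,t_d$ to a transcendence basis of $k$ over $\Q$. Let $k_0\subset\bar k$ be the algebraic closure of the field generated by the additional elements. Then $\bar k$ is the union of the finite extensions $F$ of $F_0$. The $K$-groups of varieties, with or without a bound on the dimension, commute with this union, and so does the homology of $\Cr_n$. If (1) or (2) fails over $k$, it therefore fails over some $F$. By Theorem \ref{thm_Trop}, the image of $\alpha$ in $H_m(G_n,\cP_n)$ is then zero.

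Passing to recession cones, $f\mapsto\lim_{s\to\infty}f(s\,\cdot\,)$, is a $G_n$-equivariant map $\cP_n\to\mathcal{Q}$ preserving $1_{\R^n}$. Translations act trivially on $\mathcal{Q}$. The rational chains of a torsion-free abelian group are naturally quasi-isomorphic to its rational exterior algebra. Hence $H_m(\Mon_n,\Q)\to H_m(G_n,\mathcal{Q})$ is the direct sum of the maps
\[
H_i(\Lambda,E_j)\longrightarrow H_i(\Lambda,\mathcal{Q}\otimes E_j).
\]
Lemma \ref{lem_Interior} now says that $\alpha$ is a boundary class, a contradiction.

It remains to treat the motivic realization. It sends $\Gm^n$, with its group action, to the motive with compact support $M^c(\Gm^n)$. The slice filtration of this motive is functorial, and its graded pieces are $\Lambda^l\Z^n\otimes\Z(l)[n+l]$. Their spaces of automorphisms are discrete, and $\Mon_n$ acts on them through $\GL_n(\Z)$. By the additivity theorem, the map from $B\Mon_n$ to the $K$-theory of motives factors through $B\GL_n(\Z)$. So it kills the summands with $j>0$.
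\end{proof}

\begin{corollary}
\leavevmode
\begin{enumerate}
\item Let $w\geq4$ be even. The torus $\Gm^2$ contributes subspaces of dimension $\dim S_w(\SL_2(\Z))$ to $K_{w-1}(\V_\C)_\Q$ and to $H_{w-1}(\Cr_2(\C),\Q)$.
\item For every $n\geq2$, the torus $\Gm^n$ contributes a class to $K_*(\V_\C)_\Q$ which has zero motivic realization and does not come from varieties of dimension less than $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Over $\C$ we may take $d$ as large as we like. By the Cauchy formula, every irreducible polynomial representation of $\GL_n$ of degree $j$ is then a summand of $E_j$. Twisting by $\det^2$ does not change a representation of $\Lambda$. So every irreducible algebraic representation occurs in some $E_j$ with $j>0$.

For (1), take $\Sym^{w-2}\Q^2\subset E_{w-2}$. By the Eichler--Shimura isomorphism, the interior $H^1$ of $\SL_2(\Z)$ with these coefficients is, over $\C$, the sum of $S_w$ and its conjugate. An element of determinant $-1$ exchanges the two. So for $\GL_2(\Z)$ the dimension is $\dim S_w$.

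For (2), Newton and Thorne \cite{NT} prove that $\Sym^{n-1}\Delta$ is a regular algebraic cuspidal automorphic representation of level one. It therefore occurs in the cuspidal cohomology of $\SL_n(\Z)$ with algebraic coefficients \cite{Cl}, and so in that of $\Lambda$, possibly after a twist by $\det$. Cuspidal cohomology embeds in interior cohomology \cite{Bo}. Dually, there is a class with $j>0$ which is not a boundary class.
\end{proof}

\section{Other realizations}

Theorem \ref{thm_Cusp} also has content for $d=0$, where $k$ can be $\Q$. Boxer, Calegari and Gee \cite{BCG} show that $\GL_n(\Z)$ has nonzero cuspidal cohomology with trivial coefficients for $n=79$, $105$ and $106$. The dual homology classes therefore survive in $K_*(\V_k)_\Q$ and in $H_*(\Cr_n(k),\Q)$ for every field $k$ of characteristic zero.

Theorem \ref{thm_Real} accepts any local invariant, and ours only uses Euler characteristics and tangent weights. Accordingly it says little about $K_0$. For $d=0$ it sends a smooth projective $X$ of dimension $n$ to $\binom{n}{r}\chi(X)$ times the class of an orthant. We have not determined which boundary classes survive; finer local invariants may be needed for that. The construction is also limited to rational coefficients, which enter through \eqref{eq_Aug} and Lemma \ref{lem_Interior}, and to characteristic zero, which enters through \S\ref{sect_Res} and the Euler integral.

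\end{document}
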